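\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GL}{\widetilde{\mathrm{GL}}{}_2^+(\R)}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title[Autoequivalences of unnodal Enriques surfaces]{Derived Autoequivalences of Unnodal Enriques Surfaces}
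\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the autoequivalence group of the derived category of every unnodal complex Enriques surface. It is generated by the standard autoequivalences and a single twist. We also prove the analogue of Bridgeland's conjecture for these surfaces: the distinguished component of the stability manifold is contractible and is preserved by all autoequivalences.
\end{abstract}

\maketitle

\section{Introduction}

The bounded derived category $D(X)$ of a smooth complex projective variety always has \emph{standard} autoequivalences, which are the composites of shifts, automorphisms of $X$ and tensor products with line bundles. A basic problem is to find the rest of the group $\Aut D(X)$.

By Bondal and Orlov \cite{BO} there is nothing else if $\omega_X$ or its dual is ample. When $\omega_X$ is torsion the group is much larger. Among surfaces of this kind, abelian surfaces were treated by Orlov \cite{Or}, and bielliptic surfaces by Potter \cite{Po} and Tochitani \cite{To}. For a K3 surface, Bridgeland \cite{Br} conjectured that a distinguished component of the space of stability conditions is simply connected and is preserved by all autoequivalences. This would determine the group. Bayer and Bridgeland \cite{BB} proved it in Picard rank one.

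For an Enriques surface $X$, Macr\`i, Mehrotra and Stellari \cite{MMS} constructed the corresponding component $\Stab^\dagger(X)$ and described the action of $\Aut D(X)$ on the cohomology of the K3 cover. The kernel of this action, and with it the analogue of Bridgeland's conjecture, remained open. The K3 cover has Picard rank at least ten, so \cite{BB} does not apply. To our knowledge the group $\Aut D(X)$ has not been determined for any Enriques surface.

In this paper we solve the problem when $X$ is \emph{unnodal}, that is, contains no smooth rational curve. Such surfaces form a dense open subset of the moduli space. Let $N(X)$ be the numerical Grothendieck group, with pairing $\ang{-,-}=-\chi(-,-)$. The vectors of $N(X)\otimes\C$ whose real and imaginary parts span a positive definite plane form two components. Let $\cP^+$ be the one containing $\exp(ih)$ for ample $h$, and put
\[
\Delta=\{e\in N(X)\mid e^2=-1\},\qquad \cP_0^+=\cP^+\setminus\bigcup_{e\in\Delta}e^\perp .
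\]
Write $\Aut^0D(X)$ for the kernel of $\Aut D(X)\to O(N(X))$, and $\Aut_{nt}X$ for the finite group of numerically trivial automorphisms.

\begin{theorem}\label{thm:main}
Let $X$ be an unnodal Enriques surface. Then $\Stab^\dagger(X)$ is contractible and is preserved by $\Aut D(X)$. There is an exact sequence
\[
1\to \Aut_{nt}X\times\Z/2\to \Aut^0D(X)\to\pi_1(\cP_0^+)\to 1,
\]
where $\Z/2$ is generated by $-\otimes\omega_X$.
\end{theorem}

The spherical twist in the structure sheaf of the K3 cover descends to an autoequivalence $T$ of $D(X)$ \cite{ST,BrM}. It fits into triangles
\[
\bigl(\mathbf R\!\Hom(\cO_X,F)\otimes\cO_X\bigr)\oplus\bigl(\mathbf R\!\Hom(\omega_X,F)\otimes\omega_X\bigr)\to F\to T(F).
\]

\begin{theorem}\label{thm:gen}
Let $X$ be an unnodal Enriques surface. Then $\Aut D(X)$ is generated by $T$ and the standard autoequivalences. It is finitely presented.
\end{theorem}

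We make no claim about nodal surfaces, or about the existence of other components of the stability manifold.

As in \cite{BB}, we follow the Harder--Narasimhan factors of a point-like object while the stability condition varies. A related simplification procedure for quiver categories appears in \cite{BDL}. Those papers reduce the spread of the phases, whereas we work with the mass. We show that mass is convex on the CAT(0) space that Allcock \cite{Al} attached to the arrangement $\bigcup e^\perp$. This gives simple connectedness. A weighted form of Mukai's lemma (compare \cite[\S2]{HMS}) then shows that the mass of a point-like object can be made arbitrarily small. Most of the work takes place near points where some objects become massless. Such degenerations are studied in general in \cite{BPPW}.

Section \ref{sec:prelim} collects preliminary material. Section \ref{sec:mass} proves convexity and contractibility. In Section \ref{sec:twist} we study the group generated by $T$ and the standard autoequivalences. Section \ref{sec:proof} completes the proofs.

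\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is an unnodal complex Enriques surface. Thus every effective divisor on $X$ is nef, and the ample cone is the positive cone. The K3 cover is $q\colon Y\to X$, with involution $\iota$.

\subsection{The lattice}

The Mukai vector identifies $N=N(X)$ with the lattice of triples $(r,c,s)\in\Z\oplus\Num(X)\oplus\frac12\Z$ satisfying $2s\equiv r \pmod 2$, with $(r,c,s)^2=c^2-2rs$. It is odd and unimodular of signature $(2,10)$. The class $v=(0,0,1)$ of a point is characteristic, so every isometry preserves $v+2N$.

Elements of $\Delta$ are called \emph{roots}. They have odd rank. Two roots spanning a negative definite plane are orthogonal. The functor $T$ acts as the reflection $(r,c,s)\mapsto(-2s,c,-r/2)$ in the root $e_0=[\cO_X]=(1,0,\frac12)$.

\begin{lemma}\label{lem:round}
Let $b\in\Num(X)_\Q$ have denominator $d\ge2$. There is $D\in\Num(X)$ with $-1\le(b-D)^2<0$. If $d\geq3$, one can arrange $(b-D)^2\ge-1+1/d$.
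\end{lemma}

\begin{proof}
The lattice $\Num(X)=U\oplus E_8(-1)$ is unimodular and is spanned by primitive isotropic vectors. Choose such a vector $f$ with $b\cdot f\notin\Z$, and with $2b\cdot f\notin\Z$ if $d\ge3$. Translate $b$ by a lattice vector so that $0<|b\cdot f|\le\frac12$. Now use $(b+nf)^2=b^2+2n\,b\cdot f$.
\end{proof}

\begin{lemma}\label{lem:K3roots}
Let $\delta\in N(Y)$ satisfy $\delta^2=-2$ and $\ang{\delta,\iota\delta}\le1$. Then $\delta=q^*e$ for a root $e$.
\end{lemma}

\begin{proof}
Write $\delta=(r,D,s)$ and $d=q_*D$. Since $d^2=D^2+D\cdot\iota D$ is even, so is $\ang{\delta,\iota\delta}$. By the Hodge index theorem $(D-\iota D)^2=-4-2\ang{\delta,\iota\delta}$ is at most zero, with equality only if $D=\iota D$. In that case $D=q^*c$, the number $rs=c^2+1$ is odd, and $e=(r,c,s/2)$ works.

Otherwise $(D-\iota D)^2=-4$, so $d^2=2D^2+2\equiv2\pmod4$. Apply Lemma \ref{lem:round} to $d/2$. After changing $D$ by a pullback we get $d^2=-2$ and $D^2=-2$. Then $\pm D$ is effective, hence so is $\pm d$. This is impossible on an unnodal surface.
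\end{proof}

\subsection{Stability conditions}

We write central charges as $Z=\ang{\Omega,-}$. The objects whose phases lie in an interval $I$ form the category $\mathcal S_\sigma(I)$, and $F^{\ge a}$, $F^{<a}$ denote Harder--Narasimhan (HN) truncations. The \emph{stable factors} of $F$ are the Jordan--H\"older factors of its HN factors.

An $\iota$-invariant stability condition on $Y$ induces one on $X$, in which $F$ is semistable exactly when $q^*F$ is \cite{MMS}. The induced condition is invariant under $-\otimes\omega_X$. The component $\Stab^\dagger(X)$ consists of induced conditions.

\begin{proposition}\label{prop:stab}
\begin{enumerate}[(1)]
\item The map $\sigma\mapsto\Omega$ is a covering $\Stab^\dagger(X)\to\cP_0^+$.
\item For real classes $B,h$ with $h$ ample and $h^2>1$, there is a continuous family $\sigma_{B,h}\in\Stab^\dagger(X)$ with $\Omega=\exp(B+ih)$. All $\cO_x$ are stable of phase $1$. The category $\mathcal S(1)$ is generated under extensions by the $\cO_x$ and the shifts $F[1]$ of slope semistable bundles of slope $B\cdot h$.
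\item Suppose $\sigma$ lies in the image of $\Stab^\dagger(X)$ under an autoequivalence, has $\Omega\in\cP^+$, and makes all $\cO_x$ stable of the same phase. Then $\sigma\in\Stab^\dagger(X)$. Up to the action of $\GL$ we have $\Omega=\exp(B+ih)$, and the path $\exp(B+ith)$, $t\ge1$, lifts to a path from $\sigma$ into the family in (2).
\item For $\sigma\in\Stab^\dagger(X)$, the class $w$ of a stable object has $w^2\ge-1$. For every root $e$ there is a semistable object of class $2e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (1)--(3) are the invariant parts of Bridgeland's results for $Y$; see \cite[Theorem 1.1, \S6, \S\S10--11]{Br} and \cite[Theorem 1.2, \S3]{MMS}. We only need to identify the deleted hyperplanes. They are the $(q_*\delta)^\perp$ with $\delta^2=-2$. The class $q_*\delta$ is nonzero, because no $(-2)$-class in $\mathrm{NS}(Y)$ is orthogonal to an ample class. Its square is $-2+\ang{\delta,\iota\delta}$, and this must be negative if the hyperplane meets $\cP^+$. Now apply Lemma \ref{lem:K3roots}.

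A stable object $A$ has $\chi(A,A)\le2$. Equality forces $A\cong A\otimes\omega_X$ and $\Ext^1(A,A)=0$. Then $q^*A=S\oplus\iota^*S$ with $S$ spherical and $\chi(S,\iota^*S)=0$, contradicting Lemma \ref{lem:K3roots}. Finally, $Y$ has a semistable object of class $q^*e$, by \cite[Theorem 6.8]{BM} and closedness of semistability. Its pushforward has class $2e$.
\end{proof}

We also use the local finiteness of walls \cite[\S9]{Br}, in the following form. Stability of an object is an open condition. For fixed $F$ and $\sigma$, and for $\sigma'$ near $\sigma$, every $\sigma'$-stable factor of $F$ is a subquotient, in some $\mathcal S_\sigma(\phi)$, of the corresponding HN factor of $F$.

\subsection{The period domain}

The quotient $\cD=\cP^+/\mathrm{GL}_2^+(\R)$ is the tube domain of points $z=B+ih$ with $h$ ample. We represent $z$ by $\Omega=\exp(z)/\sqrt{h^2}$, up to a unit complex number. Thus
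\[
\ang{\Omega,\Omega}=0,\qquad \ang{\Omega,\overline\Omega}=2,\qquad |Z(v)|=1/\sqrt{h^2}.
\]
Let $P$ be the positive plane of $\Omega$. The tangent space of $\cD$ is $P^\perp\otimes\C$, with the symmetric metric $|\xi|^2=-\ang{\xi,\bar\xi}$.

For a root $e=(r,c,s)$ with $r>0$, put $b=c/r$. The denominator of $b$ is $r$, so $b$ determines $e$. We have
\begin{equation}\label{eq:root}
\ang{\exp z,e}=-\tfrac r2\bigl((z-b)^2+r^{-2}\bigr).
\end{equation}
Hence the hyperplane $H_e\subset\cD$ is given by
\begin{equation}\label{eq:hyp}
(B-b)\cdot h=0,\qquad h^2=r^{-2}+(B-b)^2 .
\end{equation}
On $H_e$ we have $h^2\le r^{-2}$, with equality exactly when $B=b$.

Put $\cD^\circ=\cD\setminus\bigcup H_e$ and $M=\Stab^\dagger(X)/\GL$. Then $M\to\cD^\circ$ is a covering. The $\sigma_{B,h}$ form a sheet $V\subset M$ over the convex set $\{h^2>1\}$. Let $\widetilde M$ be the universal cover of $M$, and $\widehat M$ its metric completion. Points of $\widetilde M$ are called \emph{regular}.

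The $H_e$ form a locally finite family of totally geodesic submanifolds that meet orthogonally. The same arrangement occurs in the moduli theory of Enriques surfaces.

\begin{theorem}[Allcock \cite{Al}]\label{thm:allcock}
The space $\widehat M$ is CAT(0), and $\widetilde M$ is contractible.
\end{theorem}

\subsection{Weights}\label{sec:weights}

Fix $\sigma\in\Stab^\dagger(X)$. If $F$ has HN factors $A_i$ of phases $\phi_i$, put
\[
u(F)=\sum e^{-i\pi\phi_i}[A_i]\in N\otimes\C,\qquad m(F)=\sum|Z(A_i)|=\ang{\Omega,u(F)}.
\]
The number $m(F)$ is the \emph{mass} of $F$.

Represent each object by a bounded complex of vector bundles, and its HN filtration by subcomplexes with locally free quotients. Let $C(F,G)$ be the Dolbeault complex of $\mathcal Hom^\bullet(F,G)$. The \emph{weight} of a nonzero cochain of degree $k$ is $k+\lambda$, where $\lambda$ is maximal such that the cochain maps $F^{\ge a}$ into $G^{\ge a+\lambda}$ for all $a$. Weights are superadditive under composition.

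The first page of the associated spectral sequence is
\[
E_1(F,G)=\bigoplus\Ext^k(A_i,A'_j),
\]
where the $A'_j$ are the HN factors of $G$. A summand has weight $k+\phi(A'_j)-\phi(A_i)$. By Serre duality, nonzero summands have weight in $[0,2]$.

A finitely filtered complex of vector spaces is a direct sum of filtered complexes of dimension one or two. So there are cochains, whose leading terms form a basis of $E_1(F,G)$, of two kinds:
\begin{itemize}
\item \emph{unpaired} cocycles, which give a basis of $\Ext^*(F,G)$ adapted to the induced filtration;
\item \emph{pairs} $f,df$ of weights $\alpha$ and $\beta+1$, with $0\le\alpha<\beta\le1$. We call $(\alpha,\beta)$ the \emph{type} of the pair.
\end{itemize}
The weights and types do not depend on the models. Indeed, the graded pieces with $\lambda<0$ have no cohomology in degrees $\le0$, so isomorphisms lift to filtered quasi-isomorphisms.

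The trace pairing between $C(F,G)$ and $C(G,F\otimes\omega_X)$ respects the filtrations and is perfect on $E_1$. It takes unpaired weights $t$ to $2-t$, and types $(\alpha,\beta)$ to $(1-\beta,1-\alpha)$. Summing over the weights $t$ of a basis of $E_1(F,G)$ gives
\begin{equation}\label{eq:fourier}
\sum e^{i\pi t}=-\ang{u(F),\overline{u(G)}}.
\end{equation}
A pair contributes $e^{i\pi\alpha}-e^{i\pi\beta}$, whose real part is positive.

\section{Convexity of the mass}\label{sec:mass}

Fix $E\in D(X)$. Using normalized vectors $\Omega$, we regard $m=m(E)$ as a continuous function on $M$ and on $\widetilde M$.

By local finiteness of walls, $u=u(E)$ is continuous in $\sigma$, and $m$ is differentiable with $dm=\re\ang{d\Omega,u}$. For $\sigma'$ near $\sigma$, summing over the $\sigma'$-stable factors also gives $m_{\sigma'}\ge\re\ang{\Omega',u_\sigma}$.

\begin{lemma}\label{lem:localconvex}
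The function $m$ is convex along Riemannian geodesics in $M$.
\end{lemma}

\begin{proof}
After multiplying $\Omega$ by a unit, a geodesic through a given point has the form
\[
\Omega(s)=(x\cosh as+x'\sinh as)+i(y\cosh bs+y'\sinh bs).
\]
Near $s=0$ the function $\re\ang{\Omega(s),u_{\sigma(0)}}$ supports $m$ from below. Its second derivative at $0$ is $\sum|Z(A_i)|(a^2\cos^2\pi\phi_i+b^2\sin^2\pi\phi_i)\ge0$. A continuous function with such a support at every point is convex.
\end{proof}

\subsection{Light and heavy objects}

Fix $p\in\widehat M$ over $\Omega_0$, with plane $P$ and charge $Z_0$. Let $\pm e_1,\dots,\pm e_k$ be the roots orthogonal to $P$; we allow $k=0$. Let $\|\cdot\|$ be the norm obtained by reversing the sign of the form on $P^\perp$. We use the chart
\[
\Omega(\xi)=\Omega_0+\xi-\tfrac14\ang{\xi,\xi}\overline\Omega_0,\qquad \xi=\xi^0-\sum_j r_je^{i\pi\theta_j}e_j\in P^\perp\otimes\C,
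\]
where $\xi^0\perp e_j$ for all $j$. Thus $Z(e_j)=r_je^{i\pi\theta_j}$. Normalizing $\Omega(\xi)$ multiplies it by $1+O(|\xi|^2)$, which does not affect the limits and first derivatives below.

A neighbourhood of $p$ has coordinates $(\xi^0,r_j,\theta_j)$ with $\theta_j\in\R$, where $\theta_j$ is forgotten when $r_j=0$. Up to a factor $1+O(|\xi|)$, its metric is that of the product of a Euclidean space with $k$ flat cones of infinite angle. The regular points of this neighbourhood give a continuous family of stability conditions with vectors $\Omega(\xi)$. We shrink the neighbourhood when necessary, and $C$ denotes constants independent of $\theta$.

\begin{lemma}\label{lem:light}
There are objects $S_j$ of class $e_j$ which are stable of phase $\theta_j$ at every regular point near $p$. They satisfy
\[
\Ext^*(S_j,S_j)=\C,\qquad \Ext^*(S_j,S_j\otimes\omega_X)=\C[-2],
\]
and $\Ext^*(S_j,S_l)=\Ext^*(S_j,S_l\otimes\omega_X)=0$ for $j\ne l$.

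Call the shifts of $S_j$ and $S_j\otimes\omega_X$ \emph{light of index $j$}, and all other stable objects \emph{heavy}. The class $w$ of a heavy object satisfies $\|w\|\le C|Z(w)|$. In particular $|Z(w)|$ is bounded below.
\end{lemma}

\begin{proof}
If $w^2\ge-1$ then $\|w\|^2\le2|Z_0(w)|^2+1$. Hence $\|w\|\le C|Z_0(w)|$ for all such $w\ne\pm e_j$, and the inequality persists near $p$. So every stable object of small mass has class $\pm e_j$.

A semistable object of class $2e_j$ has small mass. Its stable factors have a common phase and the $e_l$ are linearly independent, so they have class $e_j$. For the same reason an object of class $e_j$ is never strictly semistable. A stable one therefore remains stable throughout the neighbourhood.

Two stable objects of class $e_j$ and the same phase have $\chi=1$, so they agree up to $\omega_X$. As the rank is odd, determinants show that $S_j\not\cong S_j\otimes\omega_X$. The Ext groups now follow from Serre duality and the Euler form, computed at a point where all $\theta_j$ agree.
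\end{proof}

Let $u^0$ be the component of $u$ orthogonal to all $e_j$.

\begin{lemma}\label{lem:lipschitz}
\begin{enumerate}[(1)]
\item Along a regular path of length $\eta$ near $p$, the largest and smallest phases of the heavy factors of an object change by at most $C\eta$. Whether it has a heavy factor does not change.
\item The vector $u^0$ has a limit as $\sigma\to p$.
\item If $\sigma\to p$ and the angles converge to $\theta\in\R^k$, then $u$ has a limit depending only on $\theta$, and the sum of the norms of the classes of the stable factors stays bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma'$ be close to a regular point $\sigma$. The $\sigma'$-stable factors are $\sigma$-semistable. The two phases of a heavy one differ by at most $C|\xi'-\xi|$, and those of a light one by $|\theta'_j-\theta_j|$. A $\sigma$-semistable object with only light factors is a direct sum of light objects. One with a heavy factor has $Z_0\ne0$, so it also has a heavy factor for $\sigma'$. This gives (1).

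A heavy class of phase $\phi$ has $\re(e^{-i\pi\phi}Z_0(w))\ge\|w\|/C$. So the sum of $\|w\|$ over the heavy factors is at most $C\|u^0\|$. If there are $n_j$ light factors of index $j$, they contribute $n_je^{-i\pi\theta_j}e_j$ to $u$. Hence the sum of $\|w\|$ over all factors is at most $C\|u\|$. Therefore
\[
\|du^0\|\le C\|u^0\|\,|d\xi|,\qquad \|du\|\le C\|u\|\,(|d\xi|+|d\theta|),
\]
in the sense of Dini derivatives. Gronwall's inequality gives (2) and (3).
\end{proof}

From now on $u^0$ denotes the limit in (2), and we set $m(p)=\ang{\Omega_0,u^0}$. The total mass of the heavy factors tends to $m(p)$ as $\sigma\to p$. By (3), $m(\sigma)\to m(p)$ if the angles converge. Thus $m(p)=\liminf_{\sigma\to p}m(\sigma)$, and $m$ is lower semicontinuous on $\widehat M$.

Let $\kappa_j=\sum e^{i\pi t}$ be the sum \eqref{eq:fourier} for $E_1(S_j,E)$, so that $\kappa_j=-e^{-i\pi\theta_j}\ang{e_j,\bar u}$. Let $\kappa_j(\theta)$ be its limit as in (3). Consider a smooth path leaving $p$ with velocity $\xi^0-\sum r_je^{i\pi\theta_j}e_j$, where all $r_j>0$. Along it, the derivative of $m$ tends to
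\begin{equation}\label{eq:derivative}
\re\ang{\xi^0,u^0}+\sum_j r_j\re\kappa_j(\theta).
\end{equation}

A nonzero morphism $f\colon S_j[n]\to E$ has weight $\lambda-\theta_j-n$, where $\lambda$ is maximal such that $f$ factors through $E^{\ge\lambda}$. The number $\lambda$ is $1$-Lipschitz for the usual metric on slicings, and slicings move with speed at most $C|d\xi|+|d\theta|$. So the weight has a limit $t_\theta(f)\in[0,2]$, continuous in $\theta$, uniformly in $f$.

\begin{lemma}\label{lem:monotone}
If $\theta'_j\le\theta_j$ and $t_\theta(f)>0$, then
\[
t_{\theta'}(f)\ge\min\{2,\;t_\theta(f)+\theta_j-\theta'_j\}.
\]
In particular $t_\theta(f)$ depends only on $\theta_j$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and take $\sigma,\sigma'$ very close to $p$, with angles $\theta,\theta'$. They are joined by a very short regular path. The morphism $f$ factors through an object $F\in\mathcal S_\sigma([\lambda,\infty))$, with $\lambda$ as above and $\lambda>\theta_j+n$.

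Put $a=\min\{\lambda-\varepsilon,\theta'_j+n+2\}$, and let $Q=F^{<a}$ with respect to $\sigma'$. By Lemma \ref{lem:lipschitz}(1), all factors of $Q$ are light. So $Q=\bigoplus Q_l$, where $Q_l$ has only factors of index $l$.

Let $S[n']$, with $S\in\{S_j,S_j\otimes\omega_X\}$, be a stable quotient of the lowest HN factor of $Q_j$. It receives a nonzero map from $Q$, and hence from $F$. Comparing $\sigma$-phases gives $n'>n$. All factors of $Q_j$ have $\sigma'$-phase below $a$, so all of them are shifted by exactly $n+1$. Hence $\Hom(S_j[n],Q)=0$, and $f$ factors through $F^{\ge a}$. Pass to the limit.
\end{proof}

\subsection{Convexity on the completion}

\begin{proposition}\label{prop:convex}
The function $m$ is convex along any geodesic of $\widehat M$ with regular endpoints.
\end{proposition}

\begin{proof}
Suppose that a regular stretch of the geodesic ends at a non-regular point $p$. The hyperplanes are totally geodesic, so the direction $(\xi^0,r_j,\theta_j)$ pointing back along this stretch has all $r_j>0$.

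In a product of cones a geodesic projects to a constant speed geodesic in each factor. Comparing with this product at small scales shows that the geodesic leaves $p$ through regular points, in a direction $(-\xi^0,r_j,\theta'_j)$ with $|\theta_j-\theta'_j|\ge1$.

Non-regular times cannot accumulate from the left. Otherwise two nearby points of the geodesic would be fixed by the same nontrivial deck transformation, namely a loop around some hyperplane. The segment between them would be fixed too, and would contain no regular points. So there are finitely many non-regular points, and $m$ is continuous along the geodesic.

By Lemma \ref{lem:localconvex} and \eqref{eq:derivative}, it remains to prove
\[
\re\kappa_j(\theta)+\re\kappa_j(\theta')\ge0\qquad\text{when }\theta_j-\theta'_j\ge1 .
\]
Pairs contribute nonnegatively. For the unpaired part, choose a basis of $\Ext^*(S_j,E)$ adapted to both limiting filtrations. Let $t,t'$ be the two weights of a basis vector. By Lemma \ref{lem:monotone}, either $t=0$, or $t'=2$, or $t+1\le t'\le 2$. In each case $\cos\pi t+\cos\pi t'\ge0$.
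\end{proof}

\begin{proposition}\label{prop:contractible}
We have $M=\widetilde M$, and $\Stab^\dagger(X)$ is contractible.
\end{proposition}

\begin{proof}
Take $E=\cO_x$. Then $m\ge|Z(v)|=1/\sqrt{h^2}$ everywhere, with equality on $V$. Join two lifts to $\widetilde M$ of one point of $V$ by a geodesic of $\widehat M$. By Proposition \ref{prop:convex} we have $m<1$ along it. So it projects into $\{h^2>1\}$, which is a simply connected subset of $\cD^\circ$. The two lifts therefore coincide.

Thus $M$ is contractible by Theorem \ref{thm:allcock}. So is $\Stab^\dagger(X)$, which is a principal bundle over $M$ with contractible fibre $\GL$.
\end{proof}

\section{The twist and the deck transformations}\label{sec:twist}

Let $G\subset\Aut D(X)$ be generated by $T$ and the standard autoequivalences. The functor $T$ acts on $\cD$ by the involution $\rho(z)=-z/z^2$.

The first lemma is a Euclidean algorithm. Arguments of this kind are used for Enriques surfaces in \cite{Yo} and for bielliptic surfaces in \cite[\S4]{Po}.

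\begin{lemma}\label{lem:euclid}
The group $G$ is transitive on the primitive isotropic vectors in $v+2N$.
\end{lemma}

\begin{proof}
Such a vector is $w=(r,c,s)$ with $r$ even and $c\in2\Num(X)$. If $r=0$ then $s$ is odd, and we apply $T$. So assume $w=r\exp(b)$ with $r\ne0$. Line bundles translate $b$ by $\Num(X)$, and $T$ changes the rank to $-rb^2$.

If $b$ has denominator at least $3$, Lemma \ref{lem:round} lets us decrease $|r|$ and keep it nonzero. If $2b\in\Num(X)$ and $b^2\notin\Z$, it lets us take $b^2=-\frac12$, with the same effect. In the remaining case $2\exp(b)\in N$, so $r=\pm2$ and $b\in\Num(X)$. We may then take $b=0$, and $T$ sends $w$ to $\pm v$.
\end{proof}

For odd $r\ge1$ let $\cD_r=\cD^\circ\cap\{h^2>r^{-2}\}$. Let $V_r\subset M$ be the component of its preimage containing $V=V_1$. By Proposition \ref{prop:contractible}, the deck group of $M$ is $\Pi=\pi_1(\cD^\circ,\cD_1)$. Let $\Pi_r\subset\Pi$ be the image of $\pi_1(\cD_r,\cD_1)$.

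\begin{definition}
Let $B+ih$ lie on $H_e$, and suppose the ray $\{B+ith\mid t\ge1\}$ meets no other hyperplane. The associated \emph{meridian} is the loop that descends the ray from $\cD_1$, circles $H_e$ positively, and returns. It is a \emph{top meridian} if $B=b$, in the notation of \eqref{eq:hyp}.
\end{definition}

\begin{lemma}\label{lem:T}
The functor $T$ preserves $\Stab^\dagger(X)$. For general ample $h_1$ with $h_1^2=1$, there is a point $\sigma_1\in V$ arbitrarily near $ih_1$ with $T^{-1}\sigma_1\in V_3$. On $M$, the functor $T^2$ acts as a top meridian of $H_{e_0}$ or its inverse.
\end{lemma}

\begin{proof}
The point $ih_1$ lies on $H_{e_0}$ and on no other hyperplane. Take $\sigma_{0,th_1}$ with $t>1$ close to $1$. The objects $\cO_X[1]$ and $\omega_X[1]$ are semistable of phase $1$, and hence stable by Lemma \ref{lem:light}. In $\mathcal S(1)$ we have
\[
0\to\cO_x\to T(\cO_x)\to\cO_X[1]\oplus\omega_X[1]\to0 .
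\]
Neither summand on the right maps nontrivially to $T(\cO_x)$. So every nonzero subobject of $T(\cO_x)$ contains $\cO_x$.

Perturb to a point $\sigma_1\in V$ at which $\cO_X[1]$ has larger phase than $\cO_x$. Then all $T(\cO_x)$ are stable of the same phase. Proposition \ref{prop:stab}(3) gives $T^{-1}\sigma_1\in\Stab^\dagger(X)$ and shows that the ray above it leads into $V$. As $\rho$ fixes $ih_1$, we get $T^{-1}\sigma_1\in V_3$.

Near $ih_1$ the map $\rho$ is the reflection in $H_{e_0}$. So in the coordinates of Section \ref{sec:mass}, $T$ changes $\theta$ by an odd integer. A short ray turns by at most $1+o(1)$ in $\theta$, and $V$ occupies the angles within $\frac12+o(1)$ of that of $\sigma_1$. Hence the integer is $\pm1$.
\end{proof}

\begin{lemma}\label{lem:meridians}
Choose one top meridian for each root of rank $r$. Together with $\Pi_r$ they generate $\Pi_{r+2}$.
\end{lemma}

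\begin{proof}
Push a general loop of $\cD_{r+2}$ into $\cD_1$ by scaling $h$. This writes it as a product of meridians of roots of rank at most $r$, and their inverses.

Consider such a meridian, at $B+ih\in H_e$. We may assume that $h^\perp$ contains no nonzero rational vector. Slide $B$ linearly to $b$, rescaling $h$ so as to stay on $H_e$. By \eqref{eq:hyp} the ray never meets another hyperplane. So every meridian equals a top meridian. Those of rank less than $r$ lie in $\Pi_r$.

It remains to show that two top meridians of a root $e$ of rank $r$ are conjugate under $\Pi_r$. Join their base points by a path in the connected set $\{b+ih\mid h^2=r^{-2}\}$, and perturb it within $H_e$ to avoid the other hyperplanes. By \eqref{eq:hyp}, any other hyperplane meeting $\{b+ih\mid h^2\ge r^{-2}\}$ has rank less than $r$. So the conjugating element is a product of meridians of such ranks and their inverses.
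\end{proof}

\begin{proposition}\label{prop:deck}
Every element of $\Pi$ is induced by an element of $G$.
\end{proposition}

\begin{proof}
We argue by induction for the groups $\Pi_r$, whose union is $\Pi$. Roots of rank one are classes of line bundles, so Lemmas \ref{lem:T} and \ref{lem:meridians} deal with $\Pi_3$.

Assume the statement for $\Pi_r$, with $r\ge3$, and let $e$ be a root of rank $r$. After tensoring with a line bundle, Lemma \ref{lem:round} allows us to assume that $a=-b^2$ satisfies $0<a\le1-1/r$. Choose an ample $h\perp b$ with $h^2=1$, and put $z_t=b+ith$. The imaginary part of $\rho(z_t)$ has square $t^2/(a+t^2)^2$. This exceeds $r^{-2}$ for $1/r\le t\le2$, because $t^2-rt+a$ is negative at both ends of the interval. So, after perturbing $h$, there is a top meridian $\mu$ of $H_e$, based at $z_2$, whose image under $\rho$ lies in $\cD_r$.

Join $z_2$ to the point below $\sigma_1$ as follows: shrink $b$ to $0$, turn $h$ to $h_1$, and then decrease $t$. This path lies in $\cD_1$, and its image under $\rho$ lies in $\cD_3$. By Lemma \ref{lem:T}, the functor $T^{-1}$ therefore sends the point of $V$ over $z_2$ into $V_r$. Hence $T^{-1}\mu T\in\Pi_r$, so $\mu$ is induced by an element of $G$. Now apply Lemma \ref{lem:meridians}.
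\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:gen}}\label{sec:proof}

Fix $\Phi\in\Aut D(X)$ with $\Phi(v)=v$. Only countably many objects are light near some point of $\widehat M$, since each is determined up to $\omega_X$ by its class and phase on an open subset of $\Stab^\dagger(X)$. Choose $x\in X$ such that, for all these objects $S$, the cohomology sheaves of $\Phi^{-1}(S)$ are locally free near $x$. Put
\[
E=\Phi(\cO_x).
\]
Then $E\cong E\otimes\omega_X$, and $\Ext^*(E,E)$ has dimensions $1,2,1$ in degrees $0,1,2$. The identity has weight $0$, so by duality $\Ext^2(E,E)$ has weight $2$. Near $x$, each $\Phi^{-1}(S)$ is a sum of shifts of $\cO_X$. Therefore:
\begin{equation}\label{eq:factor}
\parbox{0.8\textwidth}{a nonzero morphism $E\to E[n]$ that factors through a light object has $n=2$.}
\end{equation}

\subsection{A weighted Mukai inequality}

Fix $p\in\widehat M$ and keep the notation of Section \ref{sec:mass}. For a real number $y$ write $y_-=\max\{-y,0\}$.

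\begin{proposition}\label{prop:mukai}
There is $\theta\in\R^k$ such that
\[
\ang{u^0,\overline{u^0}}\le\sum_j\bigl(\re\kappa_j(\theta)\bigr)_-^2 .
\]
\end{proposition}

For a given $\theta$ we work on the ray $\xi=-s\sum e^{i\pi\theta_j}e_j$, with $s\to0^+$. By Lemma \ref{lem:lipschitz}(3), the classes of the subobjects of the HN factors of $E$ range over a finite set. The central charge is polynomial in $s$, so the collinearity relations among their charges are constant for small $s$. Hence the HN filtration of $E$ is constant for small $s$.

\begin{lemma}\label{lem:injective}
Let $A,A'$ be shifts of HN factors of $E$ whose limiting phases satisfy $\phi(A')-\phi(A)<1$. Then composition
\[
\bigoplus_{S\text{ light}}\Hom(S,A')\otimes\Hom(A,S)\to\Hom(A,A')
\]
is injective.
\end{lemma}

\begin{proof}
Only objects $S$ with $\phi(A)\le\phi(S)\le\phi(A')$ contribute, and we restrict to these. Choose $a$ so that the limiting phases lie in $(a,a+1)$, and work in the heart $\mathcal S((a,a+1])$.

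Let $I$ be the image of $A\to\bigoplus\Hom(A,S)^*\otimes S$. Its phases lie between $\phi(A)$ and $\phi(A')$. The imaginary part of $e^{-i\pi a}Z(I)$ is bounded by that of the target, which tends to zero. So $I$ has small mass, and all its factors are light. Light objects in one heart have no nontrivial extensions, so $I$ is a direct summand of the target. The map is universal, so it is surjective.

In the same way $\bigoplus\Hom(S,A')\otimes S\to A'$ is injective. A nonzero tensor gives a nonzero map between these two direct sums, and therefore a nonzero map $A\to A'$.
\end{proof}

Write $\kappa_j(\theta)=\kappa_j^{un}(\theta)+\kappa_j^{pr}(\theta)$ for the limiting contributions of the unpaired cocycles and of the pairs. Then $\re\kappa_j^{pr}\ge0$. By Lemma \ref{lem:monotone}, $\kappa^{un}_j$ is a continuous function of $\theta_j$ alone.

\begin{lemma}\label{lem:angle}
For each $j$ there is $\theta_j$ such that $\kappa_j^{un}$ is real and nonpositive.
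\end{lemma}

\begin{proof}
We may assume $\Ext^*(S_j,E)\ne0$. Let $t_{\min}$ and $t_{\max}$ be the extreme limiting unpaired weights.

First, $t_{\max}-t_{\min}\le1$. Otherwise take unpaired cocycles $f\in C(S_j,E)$ of limiting weight $t_{\min}$ and, by duality, $g\in C(E,S_j)$ of limiting weight $2-t_{\max}$. By Lemma \ref{lem:injective}, the cocycle $fg$ has nonzero leading term of weight less than $1$. The second member of a pair has weight greater than $1$. So $fg$ defines a nonzero class of weight less than $1$ in $\Ext^*(E,E)$, contradicting \eqref{eq:factor}.

Next, $t_{\min}=0$ for $\theta_j\gg0$. Indeed, fix a nonzero map $S_j[n]\to E$. Choose $a$ above the phases of all heavy factors of $E$, for all angles, using Lemma \ref{lem:lipschitz}(1). Then $E^{\ge a}$ splits according to the indices of its factors, and the summand of index $j$ is nonzero once $\theta_j+n>a$. A stable subobject of its top HN factor gives a morphism of weight $0$. The dual argument, with a map $E\to S_j[n]$, gives $t_{\max}=2$ for $\theta_j\ll0$.

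If $\kappa^{un}_j$ vanishes somewhere we are done. Otherwise it has a unique argument $\pi t^*$ with $t_{\min}\le t^*\le t_{\max}$, and $t^*$ is continuous in $\theta_j$. We have $t^*\le1$ for $\theta_j\gg0$ and $t^*\ge1$ for $\theta_j\ll0$. So $t^*=1$ somewhere.
\end{proof}

For types $I=(\alpha,\beta)$ and $J=(\alpha',\beta')$ put $k_I=e^{i\pi\alpha}-e^{i\pi\beta}$. Let $c(I,J)$ be the integral of $\pi\sin\pi\tau$ over the set of $\tau\in(0,1)$ satisfying
\begin{equation}\label{eq:window}
1+\alpha-\beta'\le\tau<1+\min\{\alpha-\alpha',\beta-\beta'\}.
\end{equation}

\begin{lemma}\label{lem:trig}
We have $c(I,J)+c(J,I)\ge\re(k_I\overline{k_J})$.
\end{lemma}

\begin{proof}
Put $a=\alpha'-\alpha$ and $b=\beta'-\beta$. If $\beta'>\alpha$ then
\[
c(I,J)=\cos\pi\max\{0,a,b\}-\cos\pi(\beta'-\alpha),
\]
and otherwise $c(I,J)=0$. Also
\[
\re(k_I\overline{k_J})=\cos\pi a+\cos\pi b-\cos\pi(\beta'-\alpha)-\cos\pi(\beta-\alpha').
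\]
Suppose the intervals $I,J$ overlap. The difference of the two sides is $0$ if $ab\le0$, and is $1-\cos\pi\min\{|a|,|b|\}$ otherwise. Suppose they are disjoint, say $\beta\le\alpha'$. The difference is $\cos\pi(\alpha'-\beta)-\cos\pi\min\{a,b\}$. This is nonnegative since $0\le\alpha'-\beta\le\min\{a,b\}\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mukai}]
Choose $\theta$ as in Lemma \ref{lem:angle}, and work on the ray with $s$ small. For $\tau\in(0,1)$, let $n_0,n_1,n_2$ be the dimensions of the parts of $E_1(E,E)$ with weights in $[0,\tau]$, $(\tau,\tau+1]$ and $(\tau+1,2]$. Checking one weight at a time in \eqref{eq:fourier} gives
\[
-\ang{u,\bar u}=\frac\pi2\int_0^1(n_0-n_1+n_2)\sin\pi\tau\,d\tau .
\]

Call a homogeneous cochain \emph{$\tau$-closed} if it has weight at most $\tau$ and its differential has weight greater than $\tau+1$. Let $z(\tau)$ be the dimension of the span of the leading terms of such cochains. It is the number of unpaired cocycles of weight at most $\tau$, plus the number of pairs with $\alpha\le\tau<\beta$. Each of these pairs contributes $2$ to $n_0-n_1+n_2$, and the other pairs contribute $0$. There are four unpaired cocycles, and one has weight $2$. Hence
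\[
n_0-n_1+n_2\ge2\,(z(\tau)-1).
\]

We now construct $\tau$-closed cochains. Let $S$ be $S_j$ or $S_j\otimes\omega_X$. In both cases $C(S,E)$ has the same list of types. For entries $I=(\alpha,\beta)$ and $J=(\alpha',\beta')$ of this list, let $f_I\in C(S,E)$ be the first member of the pair $I$. Let $g_J\in C(E,S)$ be the first member of the pair dual to $J$. Then $f_Ig_J$ has weight at least $1+\alpha-\beta'$. By the Leibniz rule, its differential has weight at least $2+\min\{\alpha-\alpha',\beta-\beta'\}$.

The product of the leading terms lies in one of the finitely many summands of $E_1(E,E)$. Discard $(I,J)$ if this summand has limiting weight at least $1$. The number of pairs is bounded, so this changes $\sum c(I,J)$ by $o(1)$. By Lemma \ref{lem:injective}, the remaining products, over all $S$, $I$ and $J$, have linearly independent leading terms. They are also independent of the leading term of the identity, since $Z_0(v)\ne0$ and so $E$ has a heavy factor. The product $f_Ig_J$ is $\tau$-closed when \eqref{eq:window} holds. Therefore, by Lemma \ref{lem:trig},
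\[
-\ang{u,\bar u}\ge\sum_j2\sum_{I,J}c(I,J)-o(1)\ge\sum_j\Bigl|\sum_Ik_I\Bigr|^2-o(1).
\]

In the limit $\ang{u,\bar u}=\ang{u^0,\overline{u^0}}-\sum|\kappa_j|^2$. Thus
\[
\ang{u^0,\overline{u^0}}\le\sum_j\bigl(|\kappa_j|^2-|\kappa_j^{pr}|^2\bigr).
\]
Write $\re\kappa_j^{pr}=y\ge0$ and $\kappa_j^{un}=-y'\le0$. The $j$th term is $(y-y')^2-y^2$, which is at most $(y-y')_-^2$.
\end{proof}

\begin{proposition}\label{prop:inf}
The infimum of $m(E)$ on $M$ is zero.
\end{proposition}

\begin{proof}
Suppose not. Then $\log m$ is lower semicontinuous and bounded below on the complete metric space $\widehat M$. By Ekeland's variational principle there is $p\in\widehat M$ with
\[
\log m(p')\ge\log m(p)-\tfrac12d(p,p')\qquad\text{for all }p'.
\]

Write $u^0=u^P+u^\perp$ according to $P\oplus P^\perp$. Then $m(p)\le\sqrt2\|u^P\|$. Take $\theta$ from Proposition \ref{prop:mukai} and put $r_j=(\re\kappa_j(\theta))_-$. The proposition gives
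\[
\ell^2:=\|u^\perp\|^2+\sum r_j^2\ge\|u^P\|^2\ge m(p)^2/2 .
\]
For the velocity with $\xi^0=\overline{u^\perp}$ and these $r_j,\theta_j$, the expression \eqref{eq:derivative} equals $-\ell^2$, and the speed is $\ell$. Increase the $r_j$ slightly so that all are positive. We get a path from $p$ along which $\log m$ decreases at a rate greater than $\frac12$ per unit length, since $1/\sqrt2>\frac12$. This is a contradiction.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
By Lemma \ref{lem:euclid} it is enough to show that our $\Phi$ lies in $G$. The open set $W=\{m(E)<\frac12\}\subset M$ is nonempty by Proposition \ref{prop:inf}, and $h^2>4$ on it.

We claim that $E$ is semistable on $W$. Consider \eqref{eq:root}, and recall that $(B-b)^2h^2\le((B-b)\cdot h)^2$. If $|(B-b)\cdot h|\ge h^2/2$ we look at the imaginary part, and otherwise at the real part. In both cases $|(z-b)^2+r^{-2}|\ge h^2/2$. So every root has $|Z(e)|\ge\sqrt{h^2}/4>\frac12$, and no stable factor of $E$ has a root as its class.

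By Proposition \ref{prop:stab}(4) and Serre duality, any two stable factors of the same phase now have $\chi\le0$. Hence $\chi(A,A)\le0$ for each HN factor $A$. As $A\cong A\otimes\omega_X$, this gives $\dim\Ext^1(A,A)\ge2$. These groups have weight $1$ in $E_1(E,E)$, and no member of a pair has weight $1$. So their dimensions add up to at most $\dim\Ext^1(E,E)=2$, which proves the claim.

Take a very general point of $W$. By Proposition \ref{prop:deck} it is $g\,\sigma_{B,h}$ for some $g\in G$ acting trivially on $\cD$. Put $\Psi=g^{-1}\Phi$. After shifting $\Psi$, the object $\Psi(\cO_x)$ has class $v$ and is $\sigma_{B,h}$-semistable of phase $1$. No bundle has slope $B\cdot h$, so Proposition \ref{prop:stab}(2) shows that it is a skyscraper sheaf.

The same then holds for all points in an open neighbourhood of $x$ \cite[Corollary 6.14]{Hu}. For any other point $x'$, the object $F=\Psi(\cO_{x'})$ is orthogonal to a dense set of skyscraper sheaves. So its cohomology sheaves $\mathcal H$ have support of dimension at most one. They satisfy $\mathcal H\cong\mathcal H\otimes\omega_X$, and $c_1(\mathcal H)^2\ge0$ because $X$ is unnodal. Thus each nonzero $\mathcal H$ has
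\[
\dim\Ext^1(\mathcal H,\mathcal H)=2\dim\Hom(\mathcal H,\mathcal H)+c_1(\mathcal H)^2\ge2 .
\]
On a surface these groups survive in the spectral sequence computing $\Ext^*(F,F)$. So $F$ is a shift of a single sheaf, of class $v$. Thus $\Psi$ sends all points to shifts of points, and is standard by \cite[Corollaries 5.23 and 6.14]{Hu}. Hence $\Aut D(X)=G$.

Let $\Gamma\subset O(N)$ be the image of $G$. The stabilizer of $v$ in $O(N)$ is $\Num(X)\rtimes O(\Num(X))$. For unnodal $X$ the image of $\Aut X$ has finite index in $O(\Num(X))$ \cite{Do}. Together with Lemma \ref{lem:euclid}, this shows that $\Gamma$ has finite index in $O(N)$. So $\cD^\circ/\Gamma$ is a smooth quasi-projective orbifold, and its orbifold fundamental group is finitely presented. By Propositions \ref{prop:contractible} and \ref{prop:deck}, this group is the image of $G$ acting on $M$.

An autoequivalence acting trivially on $M$ acts by $\pm1$ on $N$. After a shift it fixes every $\sigma_{B,h}$, and so sends points to points. It is then standard and numerically trivial. Conversely, shifts and numerically trivial standard autoequivalences act trivially on $M$. The kernel of the action is therefore
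\begin{equation}\label{eq:kernel}
\Aut_{nt}X\times\Z/2\times\Z[1],
\end{equation}
and $G$ is finitely presented.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Contractibility is Proposition \ref{prop:contractible}. The component is preserved by the standard autoequivalences, and by $T$ by Lemma \ref{lem:T}. By Theorem \ref{thm:gen} it is preserved by $\Aut D(X)$.

Thus $\Aut^0D(X)$ acts by deck transformations on the universal covering $\Stab^\dagger(X)\to\cP_0^+$. The deck group $\pi_1(\cP_0^+)$ is an extension of $\Pi$ by the group generated by $[2]$. By Proposition \ref{prop:deck}, each element of $\Pi$ is induced by an autoequivalence. This acts by $\pm1$ on $N$, so it lies in $\Aut^0D(X)$ after a shift. Hence $\Aut^0D(X)\to\pi_1(\cP_0^+)$ is surjective. By \eqref{eq:kernel} its kernel is $\Aut_{nt}X\times\Z/2$.
\end{proof}

\end{document}
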